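\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\TT}{\mathcal T}
\newcommand{\GG}{\mathcal G}
\newcommand{\JJ}{\mathcal J}
\newcommand{\RR}{\mathcal R}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\title{Periodic waves of the defocusing nonlinear Schr\"odinger equation
under localized and bounded perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every periodic travelling wave of the defocusing cubic
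Schr\"odinger equation is nonlinearly stable, up to a modulation of its phase
and position, under perturbations in $L^2(\R)$ or $H^1(\R)$. Neither the wave
nor the perturbation has to be small, and the stability constant is the same
for all waves. For bounded perturbations the same estimate holds in the spatial
mean, which gives a subharmonic stability bound independent of the period of the
perturbation. Uniformly in space, however, every wave is unstable: there are
perturbations, arbitrarily small in $C^k_b(\R)$, for which the solution is
unbounded. The $L^2$ estimate extends to all finite-gap solutions. The stability
proofs rest on a transformation of Miura type, which splits a solution into a
modulated wave and a remainder whose $L^2$ norm is exactly conserved.
\end{abstract}

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
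 iU_t+U_{xx}-|U|^2U=0,\qquad x,t\in\R,\quad U(x,t)\in\C .
\end{equation}
After a Galilean transformation and a dilation, its periodic travelling waves
take the form $e^{-it}W(x)$, where
\begin{equation}\label{ode}
 W''+W-|W|^2W=0
\end{equation}
and $|W|$ is periodic and not constant. We call such a $W$ a \emph{periodic
wave}. If $T$ is the minimal period of $|W|$, then $W(x+T)=e^{i\Phi}W(x)$ for
some $\Phi\in\R$. Up to translations and phase rotations these waves form a
two-parameter family.

Gallay and Haragus \cite{GH1} showed that small waves are spectrally stable.
They also showed that these waves are orbitally stable in $H^1$, with constants
uniform in the amplitude, under small perturbations with the same $T$ and
$\Phi$. They left open the nonlinear stability under localized or bounded
perturbations. The restriction on the amplitude was removed in \cite{GH2} for
co-periodic orbital stability and in \cite{BDN} for spectral stability.
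Subharmonic perturbations, of period $nT$, are treated in \cite{BDN,GP} by means
of a higher conserved quantity. That method works in $H^2$, in a neighborhood of
the wave which shrinks as $n\to\infty$.

For localized perturbations, the stability of plane waves is due to Zhidkov
\cite{Zh}. The first result for waves which cannot be reduced to constants is
the recent theorem of Bukieda and de Rijk \cite{BR}: cnoidal waves of the KdV
equation are modulationally stable under $H^3(\R)$ perturbations that are small
in $H^2(\R)$, with constants depending on the wave. Their method relies on the
second variation of a conserved energy. See also \cite{CGP} for the
Benjamin--Ono equation. For the periodic waves of \eqref{nls}, global existence
is known for perturbations in $H^1(\R)$ \cite{KK}, and local existence for
perturbations in $L^2(\R)$ \cite{CHKP}, but we know of no stability theorem.

Here we answer both questions of \cite{GH1}, for all periodic waves. As in
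\cite{Zh,BR}, the phase and the position of the wave are allowed to vary from
place to place. Given a window length $\ell>0$ and $s\in\{0,1\}$, let
\[
 d_s(U,y)=\inf_{\phi,\xi\in\R}\|U-e^{i\phi}W(\cdot+\xi)\|_{H^s(y,y+\ell)},
 \qquad y\in\R .
\]
We also write $e_0(V)=|V|^2$ and $e_1(V)=|V'|^2+|V|^2+|V|^4$.

\begin{Theorem}[Localized perturbations]\label{th1}
For each $\ell>0$ there is a constant $C_\ell$, depending only on $\ell$, with
the following property. Let $W$ be any periodic wave, $s\in\{0,1\}$, and
$V\in H^s(\R)$. Then the solution of \eqref{nls} with $U(0)=W+V$ is global,
$U-e^{-it}W\in C(\R,H^s(\R))$, and
\begin{equation}\label{main}
 \int_\R d_s(U(t),y)^2\dd y\le C_\ell\int_\R e_s(V)\dd x
 \qquad\text{for all }t\in\R .
\end{equation}
Moreover, for each $t$ there are real functions $\phi,\xi\in H^1_{\rm loc}(\R)$
such that
\begin{equation}\label{modul}
 \|U(t)-e^{i\phi(\cdot)}W(\cdot+\xi(\cdot))\|_{L^2}\le C\|V\|_{L^2},\qquad
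 \|\phi'\|_{L^2}+\|\xi'\|_{L^2}\le C_W\|V\|_{L^2},
\end{equation}
where $C$ is an absolute constant and $C_W$ depends only on $W$.
\end{Theorem}

For bounded perturbations we use a theorem of Klaus \cite{Kl} (see also
\cite{KWXZ}). Equation \eqref{nls} is globally well posed in the space
$M^{\infty,1}(\R)$, which satisfies $C^2_b\subset M^{\infty,1}\subset L^\infty$.
For data in $C_b^\infty(\R)$, all derivatives of the solution are bounded on
bounded time intervals.

\begin{Theorem}[Stability in the mean]\label{th2}
Let $W$ be any periodic wave, $V\in C_b^\infty(\R)$, and $U(0)=W+V$. For
$s\in\{0,1\}$ and all $t\in\R$,
\[
 \limsup_{X\to\infty}\frac1{2X}\int_{-X}^Xd_s(U(t),y)^2\dd y\le
 C_\ell\limsup_{X\to\infty}\frac1{2X}\int_{-X}^Xe_s(V)\dd x .
\]
If $V\in H^s_{\rm loc}(\R)$ and $V(x+nT)=e^{in\Phi}V(x)$ for some integer
$n\ge1$, then
\begin{equation}\label{subh}
 \int_0^{nT}d_s(U(t),y)^2\dd y\le C_\ell\int_0^{nT}e_s(V)\dd x .
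\end{equation}
\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} Applied with windows of length $2\ell$, estimate \eqref{main} bounds
$\sup_yd_s(U(t),y)$. The waves are thus orbitally stable on every bounded
interval, uniformly in its position.\\[1mm]
{\bf 2.} The constant in \eqref{subh} depends neither on $n$ nor on $W$. For
$\ell=nT$ the function $d_s$ is independent of $y$, and \eqref{subh} becomes
orbital stability in the usual sense. Since $C_\ell$ is bounded for bounded
$\ell$, the case $n=s=1$ contains \cite[Theorem~1]{GH1} for waves of nonconstant
modulus, including the uniformity in the amplitude.\\[1mm]
{\bf 3.} For $s=0$ both theorems extend to all finite-gap solutions, with
constants depending on the spectrum (Theorem~\ref{th4}). We do not treat
backgrounds with infinitely many gaps.

\medskip
The mean in Theorem~\ref{th2} cannot be replaced by a supremum, however smooth
and small the perturbation is.

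\begin{Theorem}[Instability in uniform norms]\label{th3}
For every periodic wave $W$, every integer $k\geq0$ and every $\epsilon>0$, there
is $V\in C_b^\infty(\R)$ with $\|V\|_{C^k_b}<\epsilon$ such that the solution
with $U(0)=W+V$ satisfies
\[
 \sup_{t>0}\ \sup_{y\in\R}\ \|U(t)\|_{L^1(y-1,y+1)}=\infty .
\]
\end{Theorem}

To prove Theorems~\ref{th1} and \ref{th2} we do not expand an energy around the
wave. The Lax operator of $W$ has two spectral gaps. We pick one point in each
gap and show that the two corresponding Pr\"ufer angles are global coordinates
on the orbit of $W$. The same angles are defined for any solution, so they
select a point of the orbit at each $(x,t)$. The squared distance to this point
turns out to be a conserved density.

Miura transformations were used for $L^2$ stability of solitons by Merle and
Vega \cite{MV}, and perturbation determinants for low regularity conservation
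laws in \cite{KVZ}. A positive conserved density built from Weyl functions at
nonreal spectral parameters appears in \cite{Kl}. The square-summed distance to
an isospectral torus comes from the sum rules for Jacobi matrices in
\cite{DKS,Yu}. The proof of Theorem~\ref{th3} combines Avila's construction of
thin spectra \cite{Av}, carried over to Dirac operators in \cite{EFGL}, with
nonresonant invariant tori and Baire's theorem. These last two tools were used by
Zhang \cite{Za} to construct solutions of \eqref{nls} that are not almost
periodic in time.

Section~\ref{s2} introduces the coordinates on the orbit. Theorems~\ref{th1} and
\ref{th2} are proved in Section~\ref{s3}, and Theorem~\ref{th3} in
Section~\ref{s4}. Section~\ref{s5} describes the changes needed for finite-gap
solutions, and the Appendix deals with the Cauchy problem. In
Sections~\ref{s2} and \ref{s3}, the constants $C$ and those implied by $\asymp$
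and $O(\cdot)$ are absolute.

\section{Parametrization of the periodic waves}\label{s2}

\subsection{The Lax pair}

We set $U=\sqrt2\,e^{-it}q$ and $W=\sqrt2\,w$, so that $w$ is a stationary
solution of
\begin{equation}\label{qeq}
 iq_t+q_{xx}+q-2|q|^2q=0 .
\end{equation}
This equation is the compatibility condition of the system
\begin{equation}\label{lax}
 \psi_x=L\psi,\quad \psi_t=2M\psi,\qquad
 L=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix},\quad
 M=\begin{pmatrix}-iA&B\\ B^*&iA\end{pmatrix},
\end{equation}
where $A=\lambda^2+\frac12|q|^2-\frac14$, $B=\lambda q+\frac i2q_x$, and
$B^*(\lambda)=\overline{B(\bar\lambda)}$.

For a bounded potential $q(x)$, the equation $\psi_x=L\psi$ is the eigenvalue
problem of a self-adjoint Dirac operator, with spectrum $\sigma(q)$. For
$\lambda=z\notin\sigma(q)$ it has Weyl solutions $\psi^\pm$ which decay
exponentially at $\pm\infty$, locally uniformly in $z$. They can be chosen locally
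analytic in $z$, with $\det(\psi^-,\psi^+)=1$. Let $\eta=\Im z>0$ and
\[
 I_-(x)=\int_{-\infty}^x|\psi^-|^2,\qquad I_+(x)=\int_x^\infty|\psi^+|^2 .
\]
Every solution satisfies $(|\psi_1|^2-|\psi_2|^2)_x=2\eta|\psi|^2$, hence
\begin{equation}\label{green}
 2\eta I_-=|\psi^-_1|^2-|\psi^-_2|^2,\qquad
 2\eta I_+=|\psi^+_2|^2-|\psi^+_1|^2 .
\end{equation}
So $s^-=\psi_2^-/\psi_1^-$ and $s^+=\psi_1^+/\psi_2^+$ lie in the open unit disc.
At real points outside $\sigma(q)$ they have modulus one. We shall use the
functions
\[
 \Gamma=\psi_1^-\psi_2^++\psi_2^-\psi_1^+,\qquad
 \Lambda=(\psi_1^--\psi_2^-)(\psi_2^+-\psi_1^+),\qquad
 \GG=|\psi^+|^2I_-+|\psi^-|^2I_+ .
\]
By the normalization and \eqref{green},
\begin{equation}\label{GL}
 \Gamma=\frac{1+s^+s^-}{1-s^+s^-},\qquad
 \frac2\Lambda=\frac{1+s^+}{1-s^+}+\frac{1+s^-}{1-s^-},\qquad
 \GG=\frac{\Re\Gamma}{\eta}.
\end{equation}
In particular $\Gamma$ and $\Lambda$ have positive real part for $\eta>0$.

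\subsection{The spectrum of a periodic wave}

In the rest of this section $q=w$. The invariants of \eqref{ode} are
$J=\Im(\overline WW')$ and $E=\frac12|W'|^2+\frac12|W|^2-\frac14|W|^4$. We have
$M_x=[L,M]$ and
\[
 R(\lambda):=A^2-BB^*=(\lambda^2-\tfrac14)^2+\tfrac J2\lambda-\tfrac E4 .
\]
The function $y=|W|^2$ solves $y'^2=2(y^3-2y^2+4Ey-2J^2)$. As it is periodic and
nonconstant, this cubic has roots $0\le y_1<y_2<y_3$, with $y_1\le y\le y_2<1$.
Define $\kappa_i$ by $\kappa_i^2=y_i/8$, $\kappa_2,\kappa_3>0$, and
$16\kappa_1\kappa_2\kappa_3=-J$. Then $\sum\kappa_i^2=\frac14$, so
$\kappa_3>\frac14$. Expanding the product, one checks that
\[
 R=\prod_{j=1}^2\bigl((\lambda-m_j)^2-\delta_j^2\bigr),\qquad
 m_2=-m_1=\kappa_3,\quad \delta_1=\kappa_2-\kappa_1,\quad
 \delta_2=\kappa_2+\kappa_1 .
\]
The \emph{gaps} $G_j=(\lambda_j^-,\lambda_j^+)=(m_j-\delta_j,m_j+\delta_j)$ lie in
$(-1,1)$. They are separated by an interval with midpoint $\lambda_0=-\kappa_1$.
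It is classical that $\sigma(w)=\R\setminus(G_1\cup G_2)$, see \cite{BDN,GeH}.

Let $\nu=-i\sqrt R$, with the branch $\sqrt R\sim\lambda^2$ in the upper
half-plane, continued through the gaps. It is real on the gaps. Since $M$ maps
solutions to solutions, $\psi^\pm$ are eigenvectors of $M$. Letting
$z\to i\infty$ and using $|s^\pm|<1$, we see that $M\psi^\pm=\mp\nu\psi^\pm$.
Therefore
\begin{equation}\label{proj}
 2\,\psi^-\,(\psi_2^+,-\psi_1^+)=1+M/\nu,\qquad
 \Gamma=-iA/\nu,\qquad \Lambda=-ib/\nu .
\end{equation}
Here and below $a=\frac12(B+B^*)$ and $b=A-\frac1{2i}(B-B^*)$. These are real
polynomials, and $b(2A-b)=R+a^2$.

\begin{Lemma}\label{l:gap}
Let $\gamma_j=|\nu(m_j)|$, and let $\varkappa_j$ be the distance from $m_j$ to the
other gap.

\noindent{\rm(i)} $A(\lambda_0)<0$, and both $A$ and $b$ have one root in each
$\overline{G_j}$. Moreover $|A(z)|\le4\delta_j$ for $|z-m_j|\le\delta_j$, and
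$|B|\le4\delta_j$ on $G_j$.

\noindent{\rm(ii)} $\gamma_j^2\asymp\delta_j^2\varkappa_j$, and
$|\nu(z)|\asymp\gamma_j$ for $|z-m_j|\le\frac34\delta_j$.
\end{Lemma}

\begin{proof}
Since $|w|^2\le4\kappa_2^2$, we have $A(\lambda_0)\le\kappa_2^2-\kappa_3^2<0$. In
the interior of $\sigma(w)$ we have $|A|>|B|$. So $A$ and $b$ are positive on the
two outer bands and negative on the middle one. This locates their roots and
bounds both by $4\delta_j$ in the disc. The same holds with $w$ replaced by
$e^{i\phi}w$, which gives the bound on $B$. For (ii), note that the distance from
$m_j$ to the far end of the other gap lies between $2\kappa_3$ and $2$, and that
$|z-\lambda|\asymp|m_j-\lambda|$ for every root $\lambda$ of $R$.
\end{proof}

\subsection{Angular coordinates on the orbit}

Let $\TT=\{(e^{i\phi}w(\xi),e^{i\phi}w'(\xi)):\phi,\xi\in\R\}\subset\C^2$. Since
$|w|$ is not constant, this is a smooth two-dimensional torus. We regard $A,B,a,b$
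as polynomial-valued functions on $\TT$.

We call $(c_1,c_2)\in\R^2$ \emph{admissible} if $|c_j-m_j|\le\delta_j/2$. Then
$c_2-c_1\ge2\kappa_3-\kappa_2>\frac14$. Fix such a pair, and put $\nu_j=\nu(c_j)$
and $p(\lambda)=(\lambda-c_1)(\lambda-c_2)$. Because
$|B(c_j)|^2=\nu_j^2+A(c_j)^2>0$, the relations
\begin{equation}\label{theta}
 B(c_j)=\bigl(\nu_j+iA(c_j)\bigr)e^{i\theta_j},\qquad j=1,2,
\end{equation}
define a smooth map $\Theta:\TT\to\T^2=(\R/2\pi\Z)^2$. They say that
$(e^{i\theta_j/2},e^{-i\theta_j/2})$ is an eigenvector of $M(c_j)$ for the
eigenvalue $\nu_j$. This vector is therefore parallel to $\psi^-$.

\begin{Lemma}\label{l:coord}
The map $\Theta$ is a diffeomorphism. Its inverse
$\theta\mapsto(F(\theta),F_1(\theta))$ has Lipschitz constant at most $C$.
\end{Lemma}

\begin{proof}
Take two points of $\TT$ whose images are at distance $\epsilon$, and denote
differences by $\Delta$. Then $\Delta A$ does not depend on $\lambda$, and
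$|\Delta A|\le|\Delta w|$. For real $\lambda$,
\[
 Z(\lambda)=|\Delta B(\lambda)|^2-(\Delta A)^2
\]
is a polynomial of degree at most two, in which $\lambda^2$ has coefficient
$|\Delta w|^2$. At $\lambda_0$ both points satisfy $A=-(R+|B|^2)^{1/2}$, so
$Z(\lambda_0)\ge0$. Interpolating $Z$ at $c_1,c_2$, we can write this inequality as
\[
 |\Delta w|^2\le\sum_{j=1}^2\frac{Z(c_j)}{(c_2-c_1)\,|c_j-\lambda_0|}.
\]
By \eqref{theta} and Lemma~\ref{l:gap},
$|\Delta B(c_j)|\le|\Delta A|+4\delta_j\epsilon$. Hence
$Z(c_j)\le C\delta_j(\epsilon|\Delta w|+\epsilon^2)$. Since
$|c_j-\lambda_0|\ge\delta_j/2$, we get $|\Delta w|\le C\epsilon$, and then
$|\Delta w'|=2|\Delta B(c_1)-c_1\Delta w|\le C\epsilon$. So $\Theta$ is an
injective immersion. Its image is open and compact, hence equal to $\T^2$.
\end{proof}

Since $w$ is the leading coefficient of $B$, interpolation in \eqref{theta} gives
\begin{equation}\label{F}
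 F=\sum_j(r_j+iP_j)e^{i\theta_j},\qquad r_j=\frac{\nu_j}{p'(c_j)},\qquad
 P_j(\theta)=\frac{A(c_j)}{p'(c_j)} .
\end{equation}
The $r_j$ are real constants.

\begin{Lemma}\label{l:closed}
The function $K=|F|^2-2\sum c_jP_j$ is constant, and the form
$\sum P_j\dd\theta_j$ is closed. It thus has a primitive $S$ on $\R^2$, and
$S(\theta)-\sum\bar P_j\theta_j$ is periodic for some constants $\bar P_j$. We have
\begin{equation}\label{rP}
 |r_j|+|\bar P_j|\le C\gamma_j .
\end{equation}
\end{Lemma}

\begin{proof}
From $A=\lambda^2+\frac12|F|^2-\frac14$ we find
$K=\frac12-2(c_1^2+c_1c_2+c_2^2)$ and $P_1+P_2=c_1+c_2$. A phase rotation shifts
both angles equally and leaves $A$ unchanged. So $P_1$ depends only on
$\theta_1-\theta_2$, and the form is closed. The bound on $r_j$ follows from
Lemma~\ref{l:gap}(ii).

We now estimate $\bar P_1$; the argument for $\bar P_2$ is symmetric. With
$\vartheta=\theta_j/2$, relation \eqref{theta} gives, at $\lambda=c_j$,
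\begin{equation}\label{ab}
 b=2\sin\vartheta\,(A\sin\vartheta-\nu_j\cos\vartheta),\qquad
 a+\nu_j=-2\cos\vartheta\,(A\sin\vartheta-\nu_j\cos\vartheta).
\end{equation}
Where $\sin\vartheta\ne0$, it follows that $a+\nu_j=-b\cot\vartheta$ and
\begin{equation}\label{Adth}
 A\dd\theta_j=\cot\vartheta\dd b+\dd\bigl(a+2\nu_j\log|\sin\vartheta|\bigr).
\end{equation}
Consider the loop $\theta_2=0$. On it $a(c_2)=\nu_2$ and
$b=(\lambda-\mu)(\lambda-c_2)$, where $\mu\in\overline{G_1}$ and
$a(\mu)=\pm\nu(\mu)$. The point $(\mu,a(\mu))$ determines $a$ and $b$, hence $A$
and $B$. So it runs exactly once around the oval $a^2=-R(\mu)$,
$\mu\in\overline{G_1}$. Since $a$ is affine, for $\vartheta=\theta_1/2$ we obtain
\[
 \cot\vartheta=\frac{a(\mu)}{p(\mu)}+\text{a rational function of $\mu$ alone}.
\]
Also $b(c_1)=(c_2-c_1)(\mu-c_1)$. Integrate \eqref{Adth} over
$\epsilon<\vartheta<\pi-\epsilon$ and let $\epsilon\to0$. By \eqref{ab}, $\mu-c_1$
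has a simple zero at $\vartheta=0$, so the limit is a principal value in $\mu$. The
rational part cancels between the two halves of the oval. Therefore
\[
 \pi|\bar P_1|=\Bigl|\,{\rm p.v.}\!\int_{G_1}\frac{f(\mu)}{\mu-c_1}\dd\mu\Bigr|,
 \qquad f(\mu)=\frac{\nu(\mu)}{\mu-c_2}.
\]
For $\mu\in G_1$ we have
\[
 \frac{\lambda_2^+-\mu}{c_2-\mu}\le4,\qquad
 \frac{\lambda_2^--\mu}{c_2-\mu}\le\frac{\lambda_2^--\lambda_1^-}{c_2-\lambda_1^-}
 \le8\varkappa_1 .
\]
Thus $|f|^2\le32\,\delta_1^2\varkappa_1\le C\gamma_1^2$ on $G_1$. By
Lemma~\ref{l:gap}(ii), $|f|\le C\gamma_1$ also in the disc
$|z-m_1|\le\frac34\delta_1$. Cauchy's estimate gives $|f'|\le C\gamma_1/\delta_1$
for $|\mu-c_1|\le\delta_1/8$. These two bounds imply $|\bar P_1|\le C\gamma_1$.
\end{proof}

\section{Stability}\label{s3}

\subsection{Main estimate and strategy of proof}

Let $q=w+v$ solve \eqref{qeq}, and let $(c_1,c_2)$ be admissible. For
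$\lambda=c_j$, system \eqref{lax} has solutions of the form
$\rho_j(e^{i\theta_j/2},e^{-i\theta_j/2})$ with $\rho_j>0$. In these variables it reads
\begin{align}
 \partial_x\bigl(\log\rho_j+\tfrac i2\theta_j\bigr)&=-ic_j+qe^{-i\theta_j},\label{px}\\
 \partial_t\bigl(\log\rho_j+\tfrac i2\theta_j\bigr)&=
 -2iA(c_j)+2B(c_j)e^{-i\theta_j},\label{pt}
\end{align}
where $A,B$ are now built from $q$. For $q=w$, one solution has the angles
$\theta^0=\Theta(w,w')$. Our transformation is
\[
 u=q-F(\theta),\qquad u_1=q_x-F_1(\theta).
\]
Define the vector field $Y_j(\theta)=-2c_j+2\Im(F(\theta)e^{-i\theta_j})$. Its
integral curves are the angles of the waves $e^{i\phi}w(\cdot+\xi)$, so
$Y\cdot\nabla F=F_1$ and $Y\cdot\nabla F_1=(2|F|^2-1)F$. From \eqref{px} and
Lemma~\ref{l:coord},
\begin{equation}\label{drift}
 \theta_x=Y(\theta)+O(|u|),\quad \partial_xF(\theta)=F_1+O(|u|),\quad
 \partial_xF_1(\theta)=(2|F|^2-1)F+O(|u|).
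\end{equation}

\begin{Proposition}\label{p:main}
Let $q=w+v$ be a smooth solution of \eqref{qeq} on $\R\times[0,t]$ with bounded
derivatives, and let $v_0=v(\cdot,0)$. For every $X>0$ there are an admissible pair
and a solution of \eqref{px}--\eqref{pt} such that
\begin{equation}\label{est}
 \int_{-X}^X|u(t)|^2\le C\int_{-X}^Xe_0(v_0)+\epsilon_X,\qquad
 \int_{-X}^X|u_1(t)|^2\le C\int_{-X}^Xe_1(v_0)+\epsilon_X,
\end{equation}
where $\epsilon_X$ is bounded as $X\to\infty$. If $v_0$ has compact support and
$v\in C([0,t],H^3(\R))$, the same choice works for all large $X$, and $\epsilon_X\to0$.
\end{Proposition}

The proof has a static part and a dynamic part.

\medskip\noindent{\bf Claim 1.} Let $v(x)$ be bounded with compact support, and
$q=w+v$. There are an admissible pair and a solution of \eqref{px} such that
$\|u\|_{L^2(\R)}\le C\|v\|_{L^2(\R)}$ and $\theta-\theta^0\to0$ in $\T^2$ as
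$|x|\to\infty$.

\medskip\noindent{\bf Claim 2.} For every smooth solution of \eqref{qeq},
\eqref{px}, \eqref{pt},
\[
 \partial_t|u|^2=\partial_x\JJ_0,\qquad
 \partial_t\bigl(|u_1|^2+\RR\bigr)=\partial_x\JJ_1,\qquad
 -C|u|^2\le\RR\le C(|u|^2+|u|^4).
\]
The fluxes $\JJ_0,\JJ_1$ are continuous functions of
$(q,q_x,q_{xx},\theta)\in\C^3\times\T^2$. They are bounded on bounded sets,
uniformly over admissible pairs.

\subsection{Proof of Claim 2}

By \eqref{F} and \eqref{px},
\[
 2\Re(q\bar F)=\sum_j\bigl(2r_j\,\partial_x\log\rho_j+P_j(\partial_x\theta_j+2c_j)\bigr).
\]
Lemma~\ref{l:closed} then gives the basic identity
\begin{equation}\label{id}
 |u|^2=|q|^2+K-\partial_x\Bigl(2\sum_jr_j\log\rho_j+S(\theta)\Bigr).
\end{equation}
Since $\partial_t|q|^2=-2\partial_x\Im(\bar qq_x)$, the first law holds with
\[
 \JJ_0=-2\Im(\bar qq_x)-\sum_j\bigl(2r_j\,\partial_t\log\rho_j+P_j\,\partial_t\theta_j\bigr).
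\]
The time derivatives here are expressed by \eqref{pt}.

For the second law, let $\mathcal W(q)=|q|^4-|q|^2$ and $e=|q_x|^2+\mathcal W(q)$,
so that $e_t=2\partial_x\Re(\bar q_xq_t)$. In the coordinates $(\phi,\xi)$ on $\TT$,
the form $2\Re(\bar F_1\dd F)$ equals $J\dd\phi+2|w'(\xi)|^2\dd\xi$. It is therefore
closed, and we let $S_1(\theta)$ be a primitive. Using $q=F+u$ and
$|F_1|^2-\mathcal W(F)=E$, we find
\[
 e+E=|u_1|^2+\RR+\partial_x\bigl(S_1(\theta)+2\Re(\bar F_1u)\bigr),\qquad
 \RR=\mathcal W(F+u)-\mathcal W(F)-2\Re\bigl(\bar u\,\partial_xF_1(\theta)\bigr).
\]
By \eqref{drift}, $\RR=|F+u|^4-|F|^4-4|F|^2\Re(\bar uF)+O(|u|^2)$. The bounds on
$\RR$ follow from the convexity of $|\cdot|^4$ and from $|F|\le1$. The flux is
$\JJ_1=2\Re(\bar q_xq_t)-\partial_t(S_1(\theta)+2\Re(\bar F_1u))$, with the time
derivatives expressed by \eqref{qeq} and \eqref{pt}. \qed

\subsection{Proof of Claim 1}

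We may assume $\|v\|_{L^2}>0$. Let $D_j$ be the half-disc $|z-m_j|<\delta_j/2$,
$\eta=\Im z>0$. For $z\in\overline{D_j}$, let $\psi^\pm$ be the Weyl solutions for
$w$, and let $\psi$ be the solution for $q$ that equals $\psi^-$ near $-\infty$.
Write $\psi=\alpha\psi^-+\beta\psi^+$ and
$N=\left(\begin{smallmatrix}0&v\\ \bar v&0\end{smallmatrix}\right)$. Then
$\alpha=\det(\psi,\psi^+)$, $\beta=\det(\psi^-,\psi)$, and
\begin{equation}\label{albe}
 \alpha'=\tau\alpha+\beta\det(N\psi^+,\psi^+),\qquad
 \beta'=\det(\psi^-,N\psi)=-\tau\beta+\alpha\det(\psi^-,N\psi^-).
\end{equation}
Here $\tau=\det(N\psi^-,\psi^+)=(vB^*+\bar vB)/(2\nu)$ by \eqref{proj}, with $B$
built from $w$. The limit $\alpha_\infty(z)=\alpha(+\infty,z)$ is analytic near
$\overline{D_j}$. For $\eta>0$, \eqref{green} and its analogue for $\psi$ give
\begin{equation}\label{alow}
 |\alpha|\ge|\psi_1\psi_2^+|-|\psi_2\psi_1^+|\ge2\eta\,(I\,I_+)^{1/2}>0,\qquad
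 I(x)=\int_{-\infty}^x|\psi|^2 .
\end{equation}
So $\alpha_\infty$ has finitely many zeros in $\overline{D_j}$, all real.

The quotient $\psi_1/\psi_1^-$ never vanishes, and it tends to $\alpha_\infty$ as
$x\to+\infty$, uniformly in $z$. Away from the zeros of $\alpha_\infty$ we define
\[
 h(z)=\lim_{x\to+\infty}\log\frac{\psi_1}{\psi_1^-}-\int_\R\tau\dd x,
\]
where the logarithm is continuous in $x$ and vanishes near $-\infty$. The function
$h$ is analytic in $D_j$ and continuous up to the diameter, except at those zeros.
For $\eta>0$ we have $\psi_1/(\alpha\psi_1^-)=(1-s^-s^+)/(1-ss^+)$, where
$s=\psi_2/\psi_1$. This quotient is never negative and tends to $1$ at both ends.
Hence
\begin{equation}\label{hint}
 h(z)=\int_\R\Bigl(\frac{\alpha'}\alpha-\tau\Bigr)\dd x
 =\int_\R\frac\beta\alpha\det(N\psi^+,\psi^+)\dd x,\qquad \eta>0 .
\end{equation}

\medskip\noindent{\bf Step 1: a formula for $\|u\|_{L^2}$.} Let $(c_1,c_2)$ be
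admissible with $\alpha_\infty(c_j)\ne0$. Let $(\rho_j,\theta_j)$ and
$(\rho_j^0,\theta_j^0)$ be the polar coordinates of $\psi$ and $\psi^-$ at $z=c_j$,
chosen to agree near $-\infty$. Both $\tau$ and $\alpha_\infty$ are real there, so
$\theta_j-\theta_j^0\to2\Im h(c_j)\in2\pi\Z$ as $x\to+\infty$. Interpolation gives
$\sum_jr_j\tau(x,c_j)=\Re(v\bar w)$. Subtract from \eqref{id} the same identity for
$w$, whose left side is zero, and integrate. The terms $2\Re(v\bar w)$ cancel, and
\begin{equation}\label{sum}
 \|u\|_{L^2}^2=\|v\|_{L^2}^2-2\sum_j\bigl(r_j\Re h(c_j)+\bar P_j\Im h(c_j)\bigr).
\end{equation}
By \eqref{rP}, it remains to find $c_j$ with $|h(c_j)|\le C\|v\|_{L^2}^2/\gamma_j$.

\medskip\noindent{\bf Step 2: an upper bound for $\Re h$ in $D_j$.} By
\eqref{proj} and Lemma~\ref{l:gap}, $|\Gamma|\le C\delta_j/\gamma_j$ for
$|z-m_j|\le\frac34\delta_j$, and $\Re\Gamma=0$ on $G_j$. Cauchy's estimate and
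\eqref{GL} yield
\begin{equation}\label{Gb}
 \GG(x,z)\le C/\gamma_j,\qquad x\in\R,\quad z\in D_j .
\end{equation}
Put $k_\pm=|\psi^\pm|^2/I_\pm$, $k=k_++k_-$ and $\Pi=(I_+I_-)^{1/2}$. Then
$k\Pi^2=\GG$ and $|\tau|\le\frac12|v|k\Pi$. Let $\tilde\beta=\beta(I_+/I_-)^{1/2}$ and
$\mathcal N=|\alpha|^2+|\tilde\beta|^2$. From \eqref{albe},
\[
 \tfrac12\mathcal N'-(\Re\tau)\mathcal N\le
 -\tfrac k2|\tilde\beta|^2+|v|k\Pi\,|\tilde\beta|\bigl(|\alpha|+|\tilde\beta|\bigr)
 \le|v|^2\GG\,\mathcal N .
\]
Since $\mathcal N=1$ near $-\infty$ and $|\alpha|^2\le\mathcal N$, we conclude that
$\Re h\le C\|v\|_{L^2}^2/\gamma_j$ in $D_j$.

\medskip\noindent{\bf Step 3: a bound for $|h|$ at $z_j=m_j+i\delta_j/4$.} The
function $\Xi=|\beta|^2I_+/I$ vanishes near $-\infty$. As
$|\beta'|\le|v||\psi^-||\psi|$, it satisfies
\[
 \Xi'\le-\Bigl(k_++\frac{|\psi|^2}I\Bigr)\Xi
 +2|v||\psi^-|I_+^{1/2}\,\frac{|\psi|\,\Xi^{1/2}}{I^{1/2}}
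 \le-k_+\Xi+|v|^2\GG .
\]
Thus $\int k_+\Xi\le\int|v|^2\GG$. By \eqref{hint} and \eqref{alow},
\begin{equation}\label{hz}
 |h|\le\frac1{2\eta}\int_\R|v|\,k_+\Xi^{1/2}\dd x\le
 \frac1{2\eta}\bigl(\sup_xk_+\bigr)^{1/2}\bigl(\sup_x\GG\bigr)^{1/2}\|v\|_{L^2}^2 .
\end{equation}
To bound $k_+$ at a given $x$, rotate the phase of $w$ so that $s^+\ge0$ at that
point; this does not change $k_+$. By \eqref{green}, \eqref{GL} and \eqref{proj},
\[
 k_+=2\eta\,\frac{1+|s^+|^2}{1-|s^+|^2}\le2\eta\,\frac{1+s^+}{1-s^+}
 \le\frac{4\eta}{|\Lambda|}=\frac{4\eta|\nu|}{|b|}.
\]
Lemma~\ref{l:gap} gives $|b(z_j)|\ge\eta\varkappa_j$, so
$k_+\le C\gamma_j/\varkappa_j\le C\delta_j^2/\gamma_j$. Together with \eqref{Gb} and
\eqref{hz}, this proves $|h(z_j)|\le C\|v\|_{L^2}^2/\gamma_j$.

\medskip\noindent{\bf Step 4: the choice of $c_j$.} Take
$H=C\|v\|_{L^2}^2/\gamma_j$ such that $\Re h<H$ in $D_j$ and $|h(z_j)|\le H$. The
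function $\chi=\Re\sqrt{H-h}$ is positive and harmonic in $D_j$, and
$|H-h|\le2\chi^2$. The harmonic measure $\omega_*$ of the diameter of $D_j$, seen
from $z_j$, is an absolute constant. By the minimum principle,
\[
 \omega_*\inf\chi\le\chi(z_j)\le\sqrt{2H},
\]
where the infimum is over the points of the diameter at which $\alpha_\infty\ne0$.
So $|h(c_j)|\le CH$ at one of these points. In view of \eqref{sum}, Claim~1 is
proved. \qed

\subsection{Proof of Proposition~\ref{p:main}}

Apply Claim~1 to $v_0\mathbf 1_{[-X,X]}$. This gives an admissible pair and a
solution of \eqref{px} for $q(\cdot,0)$ on $[-X,X]$. By compatibility it extends to a
solution of \eqref{px}--\eqref{pt} on $\R\times[0,t]$.

At time zero, set $f=F(\theta)-w=v_0-u$ and $f_1=F_1(\theta)-w'$. Both are bounded by
$C$. By \eqref{drift}, $f'=f_1+O(|u|)$ and $f_1'=O(|f|+|u|)$. An integration by parts
gives
\[
 \int_{-X}^X|f_1|^2\le C\int_{-X}^X\bigl(|f|^2+|u|^2\bigr)
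 +2\Bigl|\bigl[\bar f_1f\bigr]_{-X}^X\Bigr| .
\]
Moreover $u_1=v_0'-f_1$ and $|u|^4\le C(|v_0|^4+|f|^2)$. So at time zero the integral
of $|u_1|^2+\RR$ over $[-X,X]$ is at most $C\int_{-X}^Xe_1(v_0)$ plus a boundary term.
Integrating the two laws of Claim~2 over $[-X,X]\times[0,t]$, and using
$\RR\ge-C|u|^2$ at time $t$, we obtain \eqref{est} with
\[
 \epsilon_X=C\Bigl|\bigl[\bar f_1f\bigr]_{-X}^X\Bigr|
 +C\sum_{i=0}^1\int_0^t\Bigl|\bigl[\JJ_i\bigr]_{-X}^X\Bigr|\dd t' .
\]
This quantity is bounded in $X$.

If $v_0$ has compact support, we apply Claim~1 to $v_0$ itself. Then
$\theta-\theta^0\to0$ in $\T^2$ as $|x|\to\infty$ at time zero. Since $v,v_x,v_{xx}$
tend to zero at infinity uniformly on $[0,t]$, Gronwall's lemma applied to \eqref{pt}
gives the same convergence uniformly on $[0,t]$. The fluxes therefore approach those
of the unperturbed solution. These do not depend on $x$, because the densities vanish
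identically for that solution. Hence $\epsilon_X\to0$. \qed

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}

By time reversal we may take $t>0$. For $y\in\R$, let $\tilde\theta$ be the integral
curve of $Y$ with $\tilde\theta(y)=\theta(y,t)$. Then $F(\tilde\theta)$ is a wave
$e^{i\phi}w(\cdot+\xi)$, and its derivative is $F_1(\tilde\theta)$. The field $Y$ has
Lipschitz constant at most $C$. So \eqref{drift} and Gronwall's lemma give
$|\theta-\tilde\theta|\le Ce^{C\ell}\|u(t)\|_{L^2(y,y+\ell)}$ on $[y,y+\ell]$. By
Lemma~\ref{l:coord},
\[
 d_s(U(t),y)^2\le Ce^{C\ell}\int_y^{y+\ell}\bigl(|u(t)|^2+s|u_1(t)|^2\bigr)\dd x .
\]
Integrate this over $-X<y<X-\ell$ and use \eqref{est}. Dividing by $2X$ and letting
$X\to\infty$ proves the first part of Theorem~\ref{th2}, and hence \eqref{subh} for
smooth $V$. The general case of \eqref{subh} follows by density, since a Galilean
transformation reduces the problem to the periodic one, which is globally well posed
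in $L^2$ and $H^1$ \cite{Bo}.

Next let $V\in C_c^\infty(\R)$. By the Appendix the solution is global and
$v\in C(\R,H^3)$. Now $\epsilon_X\to0$, and we obtain \eqref{main} together with
$\|u(t)\|_{L^2}\le C\|V\|_{L^2}$. Lift $\theta(\cdot,t)$ through the covering
$(\phi,\zeta)\mapsto\Theta(e^{i\phi}w(\zeta),e^{i\phi}w'(\zeta))$, which maps
$\partial_\zeta$ to $Y$. By compactness, its differential has a bounded inverse,
uniformly over admissible pairs. So \eqref{drift} gives
$|\phi'|+|\zeta'-1|\le C_W|u|$. This proves \eqref{modul}, with $\xi=\zeta-x$ and with
$-t$ absorbed into $\phi$.

Finally, a general $V\in H^s(\R)$ is a limit of test functions, and the solutions
converge in $H^s$ by the Appendix. Estimate \eqref{main} passes to the limit by
Fatou's lemma. For \eqref{modul}, use the periods of the covering to keep $\phi(0)$
and $\xi(0)$ bounded, and extract subsequences converging weakly in $H^1_{\rm loc}$.
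\qed

\section{Instability in uniform norms}\label{s4}

In this section $q=U/\sqrt2$, which solves $iq_t+q_{xx}=2|q|^2q$. For $S\subset\R$ we
write $|S|_*=\int_S\frac{\dd\lambda}{\pi(1+\lambda^2)}$. This is the harmonic measure of
$S$ seen from $z=i$.

Suppose that $\|q\|_{L^1(x-1,x+1)}\le K$. At $z=i$ we have
$|\psi_x|\le(1+|q|)|\psi|$, so \eqref{green} gives
$1-|s^\pm(x,i)|^2\ge2e^{-2(K+1)}$. By \eqref{GL}, there are positive constants
$C_K,c_K$ such that
\begin{equation}\label{sector}
 |\Gamma(x,i)|\le C_K,\qquad \arg\bigl(i\Lambda(x,i)\bigr)\ge c_K .
\end{equation}
We shall violate the second inequality by making the spectrum thin. The first lemma is
a smooth version of the construction in \cite{Av,EFGL}.

\begin{Lemma}\label{l:thin}
Let $q_0\not\equiv0$ be smooth and $T$-periodic. For all $k$ and $\epsilon,\delta>0$
there is a smooth $q_1$, whose period is a multiple of $T$, with
$\|q_1-q_0\|_{C^k_b}<\epsilon$ and $|\sigma(q_1)|_*<\delta$.
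\end{Lemma}

\begin{proof}
For real $\lambda$, let $\mathbf T(y,x)\in SU(1,1)$ be the transfer matrix of
$\psi_x=L\psi$. Let $q$ be periodic. At almost every $\lambda\in\sigma(q)$, the boundary
value of $\psi^-$ is a Floquet solution $\psi$ with $|\psi_1|^2-|\psi_2|^2=1$, and
$s^+=\overline{s^-}$. Hence $\Gamma(x,\lambda+i0)=|\psi(x)|^2$. The fundamental matrix
with columns $\psi$ and $(\bar\psi_2,\bar\psi_1)$, and its inverse, have norm at most
$\sqrt2|\psi|$. So $\|\mathbf T(y,x)\|\le|\psi(x)|^2+|\psi(y)|^2$. Since $\Re\Gamma$ is
positive and harmonic, \eqref{sector} gives
\begin{equation}\label{LS}
 \int_{\sigma(q)}\|\mathbf T(y,x)\|\,\frac{\dd\lambda}{\pi(1+\lambda^2)}\le2C_K,
 \qquad K=2\|q\|_{L^\infty},\quad x,y\in\R .
\end{equation}

Next fix $\lambda\in\R$. The map sending $v\in C_c^\infty(0,T)$ to the matrix
$\mathbf T(T,0)$ of $q_0+v$ is a submersion at $v=0$. Indeed, otherwise a nonzero
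solution of $\widetilde M_x=[L,\widetilde M]$ with values in $su(1,1)$ would be
orthogonal, for the trace form, to all off-diagonal perturbations. It would then be
diagonal on $(0,T)$, which forces $q_0\equiv0$.

Let $\mathbf T_0$ be the matrix for $v=0$. The perturbations with
$\|v\|_{C^k_b}<\epsilon$ thus realize all matrices in $\mathcal V\mathbf T_0$, for some
neighborhood $\mathcal V$ of the identity. For some $n\geq 1$, the set
$\mathcal V\mathbf T_0^n$ contains a hyperbolic matrix. If
$|{\rm tr}\,\mathbf T_0|\ge2$ we can take $n=1$; otherwise we take $\mathbf T_0^n$ close
to the identity. This gives a perturbed block of length $nT$ whose transfer matrix is
hyperbolic at $\lambda$, and hence near $\lambda$.

Choose a compact interval whose complement has measure $|\cdot|_*$ less than
$\delta/2$. By compactness there are $m$ blocks and a number $r>1$ such that, at each
$\lambda$ in this interval, one of the blocks has spectral radius at least $r$. Define
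$q_1$ by repeating each block $n'$ times in a row, concatenating these $m$ groups, and
extending periodically. Applying \eqref{LS} to each group, we get
$|\sigma(q_1)|_*<\delta/2+2mC_Kr^{-n'}$, with $K$ independent of $n'$. It remains to
take $n'$ large.
\end{proof}

We use the following facts about potentials of a fixed period $T'$.
\begin{itemize}
\item \cite{GK}: There are global Birkhoff coordinates on $H^k(\R/T'\Z)$ for each
$k\ge1$. Potentials with finitely many nonzero actions are smooth and dense, and the
nonzero actions correspond to the open gaps. The isospectral set of such a potential is
the torus on which the actions are fixed, and the flow on it is linear. Any choice of one
point in each open gap gives Dirichlet eigenvalues of some element of this torus. The
Dirichlet condition is $\psi_1=\psi_2$ at $0$ and $T'$.
\item \cite[Proposition~3.3]{BKM}: For any finite set of actions, the others being zero,
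the Jacobian determinant of the map from these actions to their frequencies is real
analytic and not identically zero.
\end{itemize}
Consequently, as in \cite{Za}, finite-gap potentials with rationally independent
frequencies are dense. By Kronecker's theorem, the forward orbit of such a potential is
dense in its isospectral torus.

\begin{Lemma}\label{l:large}
Let $q_0$, $k$, $\epsilon$ be as above, and let $K>0$. There is a smooth $q_2$, whose
period is a multiple of $T$, such that $\|q_2-q_0\|_{C^k_b}<\epsilon$ and the solution
with datum $q_2$ satisfies $\|q(t)\|_{L^1(-1,1)}>K$ for some $t>0$.
\end{Lemma}

\begin{proof}
Take $q_1$ from Lemma~\ref{l:thin} with $\delta=c_K/\pi$. The spectrum is closed, and
under a perturbation it moves by at most the $L^\infty$ norm of that perturbation. So the
conclusions of Lemma~\ref{l:thin} also hold for a nearby finite-gap potential $q_2$ with
rationally independent frequencies.

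Choose $\mu_n$ in each open gap $(\lambda_n^-,\lambda_n^+)$ of $q_2$, so close to the
left end that the complement of $\bigcup_n(\mu_n,\lambda_n^+)$ has measure $|\cdot|_*$
less than $\delta$. Let $\tilde q$ be isospectral to $q_2$, with Dirichlet eigenvalues
$\mu_n$. For $\tilde q$, the function $i\Lambda(0,z)$ maps the upper half-plane into
itself. It is analytic and real on each gap, hence increasing there. It vanishes at
$\mu_n$, because the Dirichlet eigenfunction is a Floquet solution and is therefore
proportional to $\psi^+$ or $\psi^-$.

So the harmonic function $\arg(i\Lambda(0,z))$, which takes values in $(0,\pi)$, vanishes
on each $(\mu_n,\lambda_n^+)$. This gives $\arg(i\Lambda(0,i))<\pi\delta=c_K$. By
\eqref{sector}, $\|\tilde q\|_{L^1(-1,1)}>K$. Since the forward orbit of $q_2$ accumulates
at $\tilde q$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
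Write $W=\sqrt2\,e^{i\Phi x/T}Q$, where $Q$ is $T$-periodic. By Galilean invariance,
multiplying the datum by $e^{i\Phi x/T}$ only translates the modulus of the solution at
each time. It therefore suffices to perturb $Q$.

Let $\mathcal L$ be the closure, in the Fr\'echet space $C_b^\infty(\R)$, of the smooth
functions whose period is a multiple of $T$. For each integer $K$, consider the data in
$\mathcal L$ whose solution satisfies $\|q(t)\|_{L^1(-1,1)}>K$ for some $t>0$. This set is
open by the continuity of the flow \cite{Kl}. It is dense by Lemma~\ref{l:large}, applied
with arbitrary multiples of $T$. By Baire's theorem the intersection of these sets is
dense in $\mathcal L$, so it contains data arbitrarily close to $Q$.
\end{proof}

\section{Finite-gap solutions}\label{s5}

Let $G_1,\dots,G_g$ be bounded open intervals with disjoint closures, and let $R$ be the
monic polynomial of degree $2g$ vanishing at their endpoints. Let $\TT$ be the set of
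matrices $\mathbf M$ of the same form as $M$ in \eqref{lax}, where now
\begin{itemize}
\item $A$ is real and monic of degree $g$, with one root in each $\overline{G_j}$;
\item $\deg B\le g-1$, and $A^2-BB^*=R$.
\end{itemize}
Let $F$ be the coefficient of $\lambda^{g-1}$ in $B$.

We recall the classical description of these objects \cite{GeH,Pr}. The polynomial $b$ has
one root $\mu_j$ in each $\overline{G_j}$. The points $(\mu_j,a(\mu_j))$ identify $\TT$
with the product of the $g$ ovals $a^2=-R(\mu)$, which is a smooth torus. The equations
$\mathbf M_x=[L,\mathbf M]$ and $\mathbf M_t=[2M,\mathbf M]$, with $L$ and $M$ built from
$w=F(\mathbf M)$, define commuting flows on $\TT$. The function $w(x,t)$ solves
\eqref{qeq}, and $\sigma(w)=\R\setminus\bigcup G_j$. The corresponding solutions $U_*$ of
\eqref{nls} are the \emph{finite-gap solutions}. In the definition of $d_0$ we now take
the infimum over all profiles $\sqrt2\,w(\cdot,0)$ arising from $\TT$.

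\begin{Theorem}[Finite-gap solutions]\label{th4}
Let $U_*$ be a finite-gap solution and $V\in L^2(\R)$. The solution with
$U(0)=U_*(0)+V$ is global, $U-U_*\in C(\R,L^2)$, and \eqref{main} holds for $s=0$ with a
constant depending only on $\ell$ and the gaps. For $V\in C_b^\infty(\R)$, the first
estimate of Theorem~\ref{th2} holds for $s=0$ with such a constant.
\end{Theorem}

\begin{proof}
Take $c_j$ in the middle half of $G_j$, and put $p=\prod(\lambda-c_j)$ and
$\nu=-i\sqrt R\sim-i\lambda^g$. Then \eqref{proj} holds with $\mathbf M$ in place of $M$,
\eqref{theta} defines a map $\Theta:\TT\to\T^g$, and \eqref{F} remains valid. Three points
need a new argument.

\emph{The map $\Theta$ is a diffeomorphism.} Suppose that two points have the same image.
The polynomial $Z=\Delta B\,\Delta B^*-(\Delta A)^2$ has degree at most $2g-2$ and vanishes
at each $c_j$. So $Z=pZ_1$ with $\deg Z_1\le g-2$. In the interior of each of the $g+1$
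bands, $A=\pm(R+|B|^2)^{1/2}$ with the same sign for both points. Hence $Z\ge0$ there, with
equality only where $\Delta A=\Delta B=0$. If $Z\not\equiv0$, then $Z_1$ would change sign
at least $g$ times, which is impossible. So the two points coincide. The same argument
applies to a tangent vector $(\dot A,\dot B)$ in the kernel of $\dd\Theta$, since on the
bands $A\dot A=\Re(\bar B\dot B)$ and $|B|<|A|$. Thus $\Theta$ is an injective immersion,
and hence a diffeomorphism.

\emph{The function $K$ is constant.} Write
$A=\lambda^g+A_1\lambda^{g-1}+A_2\lambda^{g-2}+\cdots$, with $A_2=0$ if $g=1$. The relation
$A^2-BB^*=R$ fixes $A_1$ and $2A_2-|F|^2$. The sum $\sum c_jP_j$ is the coefficient of
$\lambda^{-1}$ in the expansion of $\lambda A/p$ at infinity, which is $A_2$ plus a
constant.

\emph{The form $\sum P_j\dd\theta_j$ is closed.} It suffices to work on the dense open set
where all $b(c_j)\ne0$. There, by \eqref{Adth}, the form differs by an exact form from
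\[
 -\sum_j\frac{a(c_j)\dd b(c_j)}{p'(c_j)\,b(c_j)}=-\sum_j\frac{a(\mu_j)}{p(\mu_j)}\dd\mu_j .
\]
This equality is the residue theorem for $a\dd b/(bp)=O(\lambda^{-2})$. Each term on the
right is a form on a single oval, and is therefore closed.

Identity \eqref{id} and the first law of Claim~2 follow as before. In the proof of
Claim~1, bounds depending on the gaps now suffice. Estimate \eqref{Gb} is obtained in the
same way. The bounds on $r_j$, $\bar P_j$, $k_+(x,z_j)$ and the Lipschitz constant of $F$
follow by compactness. Finally, $\theta^0=\Theta(\mathbf M(x,t))$ solves
\eqref{px}--\eqref{pt} for $q=w$, with $u\equiv0$. So the rest of Section~\ref{s3}, for
$s=0$, and the Appendix apply without change.
\end{proof}

\appendix
\section*{Appendix: The Cauchy problem}

The perturbation $v=q-w$ solves
\[
 iv_t+v_{xx}+v=2\bigl(|w+v|^2(w+v)-|w|^2w\bigr),
\]
where $w$ is smooth with bounded derivatives. The right side is bounded in $H^k$ by
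$C_k(1+\|v\|_{L^\infty}^2)\|v\|_{H^k}$ for each $k\ge0$. Put $m(t)=1+\|v(t)\|_{L^2}^2$. The
usual Strichartz argument \cite{Ts} gives a unique solution in $C_tL^2\cap L^4_tL^\infty$
on $[t_0,t_0+\tau]$, where $\tau=c\,m(t_0)^{-2}$, with norm at most $Cm(t_0)^{1/2}$. On this
interval, $H^k$ regularity persists and the solution depends continuously on the datum in
$H^k$. It therefore suffices to bound $m(t)$ for $v_0\in C_c^\infty(\R)$, in terms of $t$
and $\|v_0\|_{L^2}$ only.

As long as such a solution exists, Proposition~\ref{p:main} gives
$\|u(t)\|_{L^2}\le C\|v_0\|_{L^2}$. The quartic term cancels in the derivative of the
$L^2$ norm, so $|m'|\le C\int(|v|^2+|v|^3)\dd x$. Since $v-u=F(\theta)-w$ is bounded, we
have $|v|^3\le C|v|^2+4|u|^2|v|$. Hence
\[
 |m'|\le Cm+C\|v_0\|_{L^2}^2\|v\|_{L^\infty}.
\]
By H\"older's inequality,
\[
 \int_{t_0}^{t_0+\tau}\|v\|_{L^\infty}\dd t\le C\tau^{3/4}m(t_0)^{1/2}\le C\tau\,m(t_0).
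\]
It follows that $m(t_0+\tau)\le m(t_0)\bigl(1+Cm(0)\tau\bigr)$. Iterating, we obtain
$m(t)\le Cm(0)e^{Cm(0)|t|}$. So the solution is global, and by density the same is true for
all data in $L^2(\R)$.

\end{document}
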